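# Quantum derivatives on arbitrary cycles: Weyl asymptotics and rectifiability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a weak Schatten bound and an exact Weyl law for quantum derivatives, in their div–curl form, on every rectifiable current without boundary. No doubling, Poincaré, Sobolev or curvature condition is imposed, and the constants depend only on the dimensions. Conversely, for a compactly supported $d$-cycle of finite mass, the quantum derivatives of the coordinates lie in $\mathcal L_{d,\infty}$ only if the cycle is rectifiable and carried by a set of finite Hausdorff measure.

## 1. Introduction and main results

In Connes' quantised calculus [Co], differentials are replaced by commutators, and dimension and volume are read off from singular values. Frank, Sukochev and Zanin [FSZ] showed that on $\mathbb R^d$ this works under minimal assumptions on the *function*: a Weyl law holds as soon as $\nabla f\in L_d$.

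The calculus is designed for singular spaces, so it is natural to ask for the minimal assumptions on the *space*. We answer this question for cycles of finite mass. Rectifiability and finite volume are necessary and sufficient, although under these assumptions the Laplacian need not even have discrete spectrum.

### 1.1. Quantum derivatives on cycles

Fix $d\ge2$ and $1\le p\le d-1$. Let $P$ be the orthogonal projection onto exact $p$-forms on $\mathbb R^d$. For $d=2p$, the involution $2P-1$ is the one used for conformal manifolds in [Co, CST]. Its commutator with a real function $f$ is determined by the corner $(1-P)fP$, which is given by the div–curl form $\int f\,d\alpha\wedge d\bar\beta$; compare [CLMS]. This form makes sense on any cycle.

A *cycle* is a real $d$-dimensional current $T=\vec T\,\|T\|$ of locally finite mass in an open set $\Omega\subset\mathbb R^N$, with $\partial T=0$ in $\Omega$. Its Dirichlet form is
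$$\mathcal E(u)=\int|\vec T\llcorner du|^2\,d\|T\|,\qquad u\in C_c^\infty(\Omega).$$
For $\alpha=\sum\alpha_I\,dx_I$ put $\mathcal E(\alpha)=\sum\mathcal E(\alpha_I)$. The *quantum derivative* $\mathbf df$ is defined by
$$\langle\mathbf df\,\alpha,\beta\rangle=\int_Tf\,d\alpha\wedge d\bar\beta,\qquad\deg\alpha=p-1,\quad\deg\beta=d-p-1.$$
It acts between the Hilbert spaces obtained by completion with respect to $\mathcal E$. Saying that $\mathbf df\in\mathcal L_{d,\infty}$ includes the assertion that the form is bounded. For $T=\mathbb R^d$, the maps $\alpha\mapsto d\alpha$ and $\beta\mapsto *d\beta$ are partial isometries onto the ranges of $P$ and $1-P$. In that case $\mathbf df$ has exactly the singular values of $(1-P)fP$.

A cycle is *rectifiable* if it is integration over an oriented, countably $d$-rectifiable set $S$ with a real multiplicity $\theta>0$. Then $\mathcal E(u)=\int_S|du|^2\theta\,d\mathcal H^d$, where $du$ is the tangential differential.

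**Theorem 1.1.** *Let $T$ be a compactly supported cycle in $\mathbb R^N$. Then $\mathbf dx_1,\dots,\mathbf dx_N\in\mathcal L_{d,\infty}$ if and only if $T$ is rectifiable and $\mathcal H^d(S)<\infty$. In this case*
$$c_N\,\mathcal H^d(S)\le\max_j\|\mathbf dx_j\|_{d,\infty}^d\le C_N\,\mathcal H^d(S).$$

The main result concerns the singular values $\mu_k(\mathbf df)$. Recall that $h\geq0$ is a *Hajłasz gradient* of $f$ if $|f(x)-f(y)|\le|x-y|(h(x)+h(y))$ for all $x,y\in S$ outside a null set.

**Theorem 1.2.** *Let $T$ be any rectifiable cycle in $\Omega$. Let $f:S\to\mathbb R$ have a Hajłasz gradient $h\in L_d(S,\mathcal H^d)\cap L_{1,\rm loc}(\|T\|)$. Then*
$$\|\mathbf df\|_{d,\infty}\le C_N\|h\|_{L_d(S,\mathcal H^d)}$$
*and*
$$\lim_{k\to\infty}k\,\mu_k(\mathbf df)^d=\kappa\int_S|df|^d\,d\mathcal H^d,\qquad\kappa=\binom{d-2}{p-1}\frac1{d(2\pi)^d}\int_{\mathbb S^{d-1}}(1-s_d^2)^{d/2}ds.$$

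The theorem applies, for instance, to the reduced boundary of any set of finite perimeter. On $\mathbb R^d$ its hypothesis means $\nabla f\in L_d$ [Ha], so it contains the upper bound and the asymptotics of [FSZ] for the involution $2P-1$.

For $d=2$ the operator $\mathbf df$ is intrinsic and conformally invariant, and the result takes the following form.

**Corollary 1.3.** *Let $f$ be real and locally integrable on an arbitrary Riemann surface. Then $\mathbf df\in\mathcal L_{2,\infty}$ if and only if $df\in L_2$. In this case $k\mu_k(\mathbf df)^2\to\|df\|_2^2/(8\pi)$ and*
$$(2\pi)^{-1/2}\|df\|_2\le\sup_n\,n^{-1/2}\sum_{k<n}\mu_k(\mathbf df)\le\pi^{-1/2}\|df\|_2 .$$

We now compare these results with earlier work. On $\mathbb R^d$, the weak Schatten bound goes back to the appendix of [CST]. Frank [Fr1] used it to prove a div–curl inequality for orthonormal systems. Recent Euclidean extensions include [Fr2] and the operator-valued Weyl laws of [MXZ]. On metric spaces, Hytönen [Hy] obtains the bound, and asymptotics up to constants, for singular integral commutators. He assumes Ahlfors regularity and a Poincaré inequality. The Dirichlet energy of a current was studied by Portegies [Po].

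The closest results with constants independent of the geometry are the Wente inequalities of Bethuel–Ghidaglia [BG], Topping [To] and Ge [Ge]. They control the largest singular value when $d=2$. We know of no earlier bound of this kind giving the decay of the singular values.

### 1.2. Spectral asymptotics for Jacobian forms

The bounds and asymptotics above come from results of an intrinsic nature. A *Riemannian cycle* is a rectifiable cycle together with a measurable inner product $g$ on the approximate tangent spaces of $S$. On each compact subset of $\Omega$, we require that $g$ dominates a positive multiple of the Euclidean metric and that the measure $m=\theta\,\mathrm{vol}_g$ is finite. By Whitney's embedding theorem, every oriented Riemannian manifold, complete or not, is an example.

Pointwise norms and the Hodge star refer to $g$. The norms $\|df\|_q$ refer to $\mathrm{vol}=\mathrm{vol}_g$, *without* multiplicity. Let $L_2(T)$ be the space of complex 1-forms that are square integrable for $m$. Let $H\subset L_2(T)$ be the closure of $dC_c^\infty(\Omega)$, and from now on let $P$ be the projection onto $H$.

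An *admissible Jacobian* is a form
$$b=df\wedge dx_1\wedge\dots\wedge dx_{d-2},$$
where $f,x_1,\dots,x_{d-2}$ are any real locally Lipschitz functions with $|dx_i|\le1$ and $\|df\|_2<\infty$. If $d\ge3$ we also require $\|df\|_\infty<\infty$. Define $K_b$ on $H$ by
$$\langle K_b\,du,dv\rangle=\int_Tu\,b\wedge d\bar v .$$

**Theorem 1.4.** *Let $b$ be an admissible Jacobian on a Riemannian cycle.*

*(a) One has $\|K_b\|_{d,\infty}^d\le C_d\|df\|_\infty^{d-2}\|df\|_2^2$. If $d=2$ and $\theta=1$, then $\sum_{k<n}\mu_k(K_b)\le(n/\pi)^{1/2}\|df\|_2$.*

*(b) Let $d\ge3$, and let $f=\sum_{k\in\mathbb Z}f_k$ be a finite sum of real locally Lipschitz functions with $|df_k|\le2^k$. Then*
$$\|K_b\|_{d,\infty}^d\le C_d\sum_k2^{k(d-2)}\|df_k\|_2^2 .$$

**Theorem 1.5.** *Let $b$ be a finite matrix whose entries are finite linear combinations of admissible Jacobians, and define $K_b$ entrywise. Then*
$$\lim_{k\to\infty}k\,\mu_k(K_b)^d=\frac1{d(2\pi)^d}\int_S\int_{\xi\in T_x^*S,\,|\xi|=1}\operatorname{tr}\big|{*}(b\wedge\xi)\big|^d\,d\xi\,d\mathrm{vol}(x).$$

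Part (a) of Theorem 1.4 is an inequality of Cwikel–Lieb–Rozenblum type. Such inequalities are usually derived from a Sobolev inequality [LS], which is not available here.

For a classical special case, take an open set of finite measure in $\mathbb R^d$ and $b=dx_1\wedge\dots\wedge dx_{d-1}$. The substitution $u=e^{isx_d}v$ shows that $iK_b$ has the eigenvalues $\pm(4E_k)^{-1/2}$, where $E_k$ are the Dirichlet eigenvalues. Thus Theorem 1.5 contains Rozenblum's Weyl law for arbitrary open sets [Ro].

We also record an application to the $H$-system. Related bounds for surfaces of constant mean curvature are in [SS].

**Corollary 1.6.** *Let $M$ be a closed oriented Riemannian $d$-manifold and $c\in\mathbb R$. At every smooth map $\Phi:M\to\mathbb R^{d+1}$, the Hessian of*
$$\frac1d\int_M|d\Phi|^d+c\int_M\Phi_0\,d\Phi_1\wedge\dots\wedge d\Phi_d$$
*has Morse index at most $C_d|c|^d\int_M|d\Phi|^d$.*

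As in [FSZ], we follow the Birman–Solomyak scheme of a priori bounds, a model problem and approximation. For the a priori bounds (Sections 3 and 4), we slice the cycle into closed curves and use a matrix version of Hurwitz's proof of the isoperimetric inequality. Orthonormality enters much as in Eden–Foias [EF]. The slices have bounded variation, an observation of Jerrard–Soner and Ambrosio–Kirchheim [JS, AK], and we exploit this through a matrix form of Gagliardo's inequality.

The flat model (Section 5) rests on [FSZ]. In Section 6 we transplant it to the cycle. The a priori bounds show that the part of the cycle left out does not contribute, however irregular it is. Section 7 contains the remaining proofs, and two examples explaining the form of the results for $d\ge3$.

## 2. Preliminaries and notation

### 2.1. Operator ideals

Singular values are indexed from $0$, and $\sigma_n(A)=\sum_{k<n}\mu_k(A)$. The quasi-norm $\|A\|_{d,\infty}=\sup_k(k+1)^{1/d}\mu_k(A)$ is equivalent to the norm $\sup_nn^{1/d-1}\sigma_n(A)$.

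A finite family of vectors is a *Bessel family* if its Gram matrix is at most $1$. By Ky Fan's principle, $\sigma_n(A)$ is the supremum of $|\sum_j\langle A\varphi_j,\psi_j\rangle|$ over Bessel families of length $n$.

Put
$$\|A\|_*=\limsup_n n^{1/d-1}\sigma_n(A),\qquad\mathcal W(A)=\lim_k k\mu_k(A)^d,$$
the latter when it exists. The kernel $\mathcal L^0$ of the seminorm $\|\cdot\|_*$ contains $\mathcal L_d$ and all products of a compact operator with an element of $\mathcal L_{d,\infty}$. The functional $\mathcal W$ is additive on finite direct sums.

We use the *limit lemma* [BS, §11.6]: if $\|A-A_\delta\|_*\to0$ and each $\mathcal W(A_\delta)$ exists, then $\mathcal W(A)=\lim\mathcal W(A_\delta)$.

For a function $s$ on $\mathbb S^{d-1}$, let $s(D)$ be the Fourier multiplier with symbol $s(\xi/|\xi|)$. Let $\phi\in L_\infty(\mathbb R^d)$ have compact support. By [FSZ, Theorem 4.1], for bounded measurable $s$,
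$$[\phi(1-\Delta)^{-1/2},s(D)]\in\mathcal L^0,\qquad[\phi,(1-\Delta)^{-1/2}]\in\mathcal L^0.\tag{2.1}$$
For continuous $s$,
$$\mathcal W\big(\phi\,s(D)(1-\Delta)^{-1/2}\big)=d^{-1}(2\pi)^{-d}\|\phi\|_d^d\|s\|_d^d.\tag{2.2}$$
This is [FSZ, Theorem 5.1] when $\phi$ is continuous. The general case follows from the limit lemma and the estimates of Cwikel and Solomyak [FSZ, Lemma 4.3 and Theorem 4.4].

### 2.2. Riemannian cycles

A locally Lipschitz function has a tangential differential a.e. on $S$. The differentials of its mollifications are locally bounded and converge weak-$*$ to it, because this holds on each $C^1$ submanifold. Consequently $du\in H$ for compactly supported Lipschitz $u$. Mollifying one function at a time, we also obtain Stokes' formula
$$\int_Tdh_1\wedge\dots\wedge dh_d=0\tag{2.3}$$
for locally Lipschitz $h_i$, one of which has compact support. In particular, $iK_b$ is symmetric for an admissible Jacobian $b$.

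Let $F:\Omega\to\mathbb R^\ell$ be locally Lipschitz, with $\ell<d$, and write $dF=dF_1\wedge\dots\wedge dF_\ell$. For a.e. $y$, the slice $T_y$ is a rectifiable current on $S_y=S\cap F^{-1}(y)$ with multiplicity $\theta$. We equip it with the restriction of $g$. The coarea formula [Fe, 3.2.22 and §4.3] gives
$$\int\phi(y)\int_{T_y}\omega\,dy=\int_T\phi(F)\,dF\wedge\omega,\qquad\int\!\!\int_{S_y}\chi\,d\mathrm{vol}\,dy=\int_S\chi\,|dF|\,d\mathrm{vol}.\tag{2.4}$$
The passage from the Euclidean metric to $g$ is pointwise linear algebra. By (2.3) and (2.4), almost every slice is a Riemannian cycle.

## 3. Abstract lemmas

### 3.1. A matrix isoperimetric inequality

For a matrix $a$ and $\lambda>0$, put
$$\mathcal N_\lambda(a)=\sum_k\min(\mu_k(a),\lambda)=\min_{a'}\big(\lambda\operatorname{rank}a'+\|a-a'\|_1\big).$$
The second expression shows that $\mathcal N_\lambda$ is subadditive. We write $\mathbf M$ for mass.

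**Lemma 3.1.** *Let $\Gamma$ be a compactly supported rectifiable 1-cycle in $\mathbb C^n\times\mathbb C^n$ with multiplicity $\vartheta$, and let $a(\Gamma)=\big(\int_\Gamma z_j\,d\bar w_k\big)_{j,k}$. Then, with an absolute constant,*
$$\mathcal N_\lambda(a(\Gamma))\le C\sqrt\lambda\int\sqrt\vartheta\,d\mathcal H^1 .$$
*If $\vartheta$ is integer-valued, then also $\mathcal N_\lambda(a(\Gamma))\le\sqrt{\lambda/\pi}\;\mathbf M(\Gamma)$.*

*Proof. Step 1.* Let $\Gamma$ be a closed curve of length $L$, parametrised on $[0,2\pi]$ with constant speed. In terms of Fourier coefficients,
$$a(\Gamma)=-2\pi i\sum_{l\ne0}l\,\hat z_l\hat w_l^* .$$
The $l$-th term has rank at most one and norm $t_l=2\pi|l||\hat z_l||\hat w_l|$. By Parseval's identity, $\sum|l|t_l\le L^2/(4\pi)$. Hence, for every $r>0$,
$$\mathcal N_\lambda(a(\Gamma))\le\sum_{l\neq0}\min(\lambda,t_l)\le\sum_{l\neq0}\Big(\lambda\big(1-\tfrac{|l|}r\big)_++\tfrac{|l|}rt_l\Big)\le\lambda r+\frac{L^2}{4\pi r}.$$
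Optimising in $r$ gives $\sqrt{\lambda/\pi}\,L$. An integral 1-cycle is a countable sum of closed curves whose lengths add up to its mass [Fe, 4.2.25]. Subadditivity now proves the second assertion.

*Step 2.* Let $\Gamma\ne0$ be general, and put $m_s=\int\min(1,\vartheta/s)\,d\mathcal H^1$ for $s>0$. We claim that there are integral cycles $\Gamma_s$, supported in a fixed ball, such that
$$\mathbf M(\Gamma/s-\Gamma_s)\le3m_s.$$

Replace $\vartheta/s$ by its integer part. Approximate the resulting current in mass by a finite sum $I$ of Lipschitz arcs [Fe, 4.1.28], so that $\mathbf M(\Gamma/s-I)\le\frac32m_s$. The shortest system of segments joining the endpoints of these arcs to their initial points has length $\sup\{\partial I(\phi):\operatorname{Lip}\phi\le1\}$, by the duality formula for minimal connections [BCL, §4]. Since $\partial\Gamma=0$, this length is at most $\frac32m_s$. Adding the segments to $I$ proves the claim.

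As $s\to0$, we have $s\Gamma_s\to\Gamma$ in mass. Letting $s,t$ run through powers of $2$, we therefore have
$$\Gamma=t\Gamma_t+\sum_{s<t}s(\Gamma_s-2\Gamma_{2s}),\qquad\mathbf M(\Gamma_s-2\Gamma_{2s})\le9m_s .$$
Since $\mathcal N_\lambda(sa)=s\mathcal N_{\lambda/s}(a)$, Step 1 gives
$$\mathcal N_\lambda(a(\Gamma))\le\sqrt{\lambda/\pi}\,\Big(4t^{-1/2}\mathbf M(\Gamma)+9\sum_s\sqrt s\,m_s\Big).$$
Let $t\to\infty$ and use $\sum_s\sqrt s\min(1,\vartheta/s)\le C\sqrt\vartheta$. ∎

### 3.2. A matrix Gagliardo inequality

**Lemma 3.2.** *Let $\Lambda$ be a compactly supported measure on $\mathbb R^\ell$ with values in the positive semidefinite $n\times n$ matrices, and suppose $\Lambda(\mathbb R^\ell)\le1$. There is a measurable matrix function $R\ge0$ with the following property. If $\beta$ is an integrable Hermitian matrix function with $\pm\partial_i\beta\le\Lambda$ for all $i$, then*
$$\sigma_k(\beta(z))\le\sigma_k(R(z))\quad\text{for all }k\text{ and a.e. }z.$$
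*For $\ell=1$ one can take $R=1$. For $\ell\ge2$ one can achieve $\int\operatorname{tr}R^{\ell/(\ell-1)}dz\le4n$.*

*Proof.* Let $\hat z_i$ denote $z$ with the $i$-th coordinate omitted. Let $A_i(\hat z_i)$ be the density of the absolutely continuous part of the corresponding marginal of $\Lambda$. Test the hypothesis with $\chi(\hat z_i)\int_{z_i}^\infty\phi$, where $\chi,\phi\ge0$ are approximate identities. Lebesgue differentiation gives
$$\pm\beta(z)\le A_i(\hat z_i)\quad\text{a.e.}$$
This settles the case $\ell=1$.

Let $\ell\ge2$. All the functions $\beta$ vanish outside a fixed cube, and we work in that cube. After adding a small positive constant to $A_i$, we have $A_i>0$ and $\int A_i\,d\hat z_i\le2$. Set
$$R=\exp\Big(\frac1\ell\sum_i\log A_i\Big).$$

Suppose that $A>0$, that $\pm\beta\le A$, and that $e$ is a unit eigenvector of $\beta\neq0$ for an eigenvalue of maximal modulus. By interpolation, $\|A^{-t/2}\beta A^{-t/2}\|\le\|\beta\|^{1-t}$ for $0\le t\le1$. Hence $\|\beta\|^t\le\langle A^te,e\rangle$. Differentiating at $t=0$ gives $\log\|\beta\|\le\langle(\log A)e,e\rangle$.

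The condition $\|A^{-1/2}\beta A^{-1/2}\|\le1$ passes to exterior powers. Thus, for orthonormal eigenvectors $e_j$ of $\beta$ belonging to $\mu_j(\beta)$,
$$\sum_{j<k}\log\mu_j(\beta)\le\sum_{j<k}\langle(\log A)e_j,e_j\rangle .$$
Average this over $A=A_1,\dots,A_\ell$ and use Ky Fan's principle. We obtain $\prod_{j<k}\mu_j(\beta)\le\prod_{j<k}\mu_j(R)$ for all $k$, which implies the asserted inequalities.

By Lieb's theorem [Li, Corollary 6.1], for Hermitian $L$ the function
$$(B_1,\dots,B_{\ell-1})\mapsto\operatorname{tr}\exp\Big(L+\frac1{\ell-1}\sum_j\log B_j\Big)$$
is jointly concave on positive definite matrices. It is also homogeneous of degree one. Apply Jensen's inequality successively in $z_1,\dots,z_\ell$. At the $i$-th step, the $i$-th matrix does not depend on $z_i$ and supplies $L$. This yields
$$\int\operatorname{tr}R^{\ell/(\ell-1)}dz\le\operatorname{tr}\exp\Big(\frac1{\ell-1}\sum_i\log\int A_i\,d\hat z_i\Big)\le4n.\qquad∎$$

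### 3.3. A summation lemma

**Lemma 3.3.** *Let $\ell=d-2\ge1$, and let $\ell'$ be its conjugate exponent. For nonnegative sequences $(r_j)_{j\ge0}$, $(\gamma_j)_{j\ge0}$ and $(e_k)_{k\in\mathbb Z}$,*
$$\sum_{j,k}\min\big(2^{k+j/\ell}r_j,\;2^{-(k\ell+j)/2}\gamma_je_k^{1/2}\big)\le C_d\|r\|_{\ell'}^{\ell/d}\|\gamma\|_1^{2/d}\|e\|_1^{1/d}.$$

*Proof.* We may assume that the three norms are finite and nonzero. Replace $r_j$ by $\sup_i2^{-|i-j|/8}r_i$, and do the same for $\gamma$ and $e$. The norms grow by bounded factors, and consecutive terms now differ by a factor of at most $2^{1/8}$.

Call the two arguments of the minimum $X$ and $Y$, and put $t_{jk}=\log_2(X/Y)$. Then
$$\min(X,Y)\le2^{-|t_{jk}|/d}X^{\ell/d}Y^{2/d}=2^{-|t_{jk}|/d}\,r_j^{\ell/d}\gamma_j^{2/d}e_k^{1/d}.$$
Raising either index by one raises $t_{jk}$ by at least $1/4$. Hence the matrix $(2^{-|t_{jk}|/d})$ has bounded row and column sums. Schur's test and Hölder's inequality finish the proof. ∎

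## 4. A priori estimates

In this section $b$ is an admissible Jacobian. For a family $\varphi=(\varphi_j)_{j=1}^n$ in $H$, put
$$I(\varphi)=\int_S|df|\Big(\theta\sum_j|\varphi_j|^2\Big)^{1/2}d\mathrm{vol}.$$
For a Bessel family, $I(\varphi)\le\sqrt n\,\|df\|_2$. Thus the next proposition contains the general bound in Theorem 1.4(a).

**Proposition 4.1.** *For Bessel families $\varphi,\psi$ of length $n$ in $H$,*
$$\Big|\sum_j\langle K_b\varphi_j,\psi_j\rangle\Big|\le C_d\,(n\|df\|_\infty)^{1-2/d}I(\varphi)^{1/d}I(\psi)^{1/d}.$$

*Proof.* It suffices to treat $\varphi_j=du_j$ and $\psi_j=dv_j$ with $u_j,v_j\in C_c^\infty(\Omega)$. The case $n=1$ then shows that $K_b$ is well defined and bounded, and the rest follows by density.

Slice $T$ by $F=(f,x_1,\dots,x_{d-2})$ and set $a_{jk}(y)=\int_{T_y}u_j\,d\bar v_k$. By (2.4),
$$\Big|\sum_j\langle K_b\varphi_j,\psi_j\rangle\Big|=\Big|\int\operatorname{tr}a(y)\,dy\Big|\le\int\|a(y)\|_1\,dy.$$

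*Step 1.* For $\tau>0$, let $\Gamma_y$ be the image of $T_y$ under $(\tau u,v/\tau):\Omega\to\mathbb C^n\times\mathbb C^n$. This map has compact support, so $\Gamma_y$ is a compactly supported rectifiable cycle. Its multiplicity at a point is at most the sum of $\theta$ over the preimages, and $a(\Gamma_y)=a(y)$. Lemma 3.1, the area formula and (2.4) give
$$\int\mathcal N_\lambda(a)\,dy\le C\sqrt\lambda\int_S|df|\Big(\theta\sum_j\big(\tau^2|\varphi_j|^2+\tau^{-2}|\psi_j|^2\big)\Big)^{1/2}d\mathrm{vol}.\tag{4.1}$$
If $\theta=1$, one can take $C=\pi^{-1/2}$. Optimising in $\tau$, we find that the left side is at most $C\big(\lambda I(\varphi)I(\psi)\big)^{1/2}$.

*Step 2.* Let $b_i$ be $b$ with its $i$-th factor omitted. For smooth $\chi$, formulas (2.3) and (2.4) give
$$\int\partial_i\chi\;a_{jk}\,dy=\pm\int_T\chi(F)\,du_j\wedge b_i\wedge d\bar v_k.\tag{4.2}$$

Suppose $d=2$. Then $\|\int\chi'a\|\le\|\chi\|_\infty$ by the Bessel property. Every test function $\phi$ has a primitive bounded by $\frac12\|\phi\|_1$. Hence $\|a(y)\|\le\frac12$ a.e., and $\|a\|_1=\mathcal N_{1/2}(a)$. The proposition follows from Step 1. Taking $\tau=1$ in (4.1) gives the explicit constant in Theorem 1.4(a).

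Suppose $d\ge3$, and normalise $\|df\|_\infty=1$. Combine the two families into one family $(w_j)_{j=1}^{2n}$. Then $ia$ is a corner of the Hermitian matrix $\beta=\big(i\int_{T_y}w_j\,d\bar w_k\big)$. By (4.2), $\pm\partial_i\beta\le\Lambda$, where $\Lambda$ is the image under $F$ of the measure $(\langle dw_j,dw_k\rangle)\,m$. Its total mass is at most $2$. Lemma 3.2 therefore gives $\int\operatorname{tr}|a|^{(d-1)/(d-2)}\le Cn$. Consequently,
$$\int\|a\|_1\le\int\mathcal N_\lambda(a)+\lambda^{-\frac1{d-2}}\int\operatorname{tr}|a|^{\frac{d-1}{d-2}}\le C\big(\lambda I(\varphi)I(\psi)\big)^{1/2}+C\lambda^{-\frac1{d-2}}n .$$
It remains to optimise in $\lambda$. ∎

The next corollary says that forms concentrated on a small set do not affect the asymptotics.

**Corollary 4.2.** *Let $W$ be a contraction with values in $H$, and let $G\subset S$ be measurable. Then, with $C$ depending only on $d$ and $f$,*
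$$\|K_bW\|_*^d\le C\big(\|df\|_{L_2(S\setminus G)}+\|1_GW\|_{\rm ess}\big).$$

*Proof.* Let $\varphi_j=We_j$, where $(e_j)$ is a Bessel family of length $n$. Then $\varphi$ is a Bessel family, and
$$I(\varphi)\le\sqrt n\,\|df\|_{L_2(S\setminus G)}+\|df\|_2\Big(\sum_{k<n}\mu_k(1_GW)^2\Big)^{1/2}.$$
Apply Proposition 4.1 and note that $\mu_k(1_GW)\to\|1_GW\|_{\rm ess}$. ∎

*Proof of Theorem 1.4(b).* Denote the sum on the right side by $E$, and assume that it is finite. Put $\ell=d-2$ and slice $T$ by $x=(x_1,\dots,x_\ell)$ into two-dimensional cycles $T_z$.

Let $u_1,\dots,u_n\in C_c^\infty(\Omega)$ have orthonormal differentials. Let $A(z)$ be the Gram matrix of their differentials on $T_z$, and put
$$\beta_k(z)=\Big(i\int_{T_z}f_k\,du_j\wedge d\bar u_l\Big)_{j,l},\qquad e_k(z)=2^{k\ell}\|df_k\|_{L_2(S_z)}^2 .$$
By (2.4), $\int\operatorname{tr}A\le n$ and $\int\sum_ke_k\le E$. As in (4.2), we have $\pm\partial_i\beta_k\le2^k\Lambda$, where $\Lambda$ is the image under $x$ of $(\langle du_j,du_l\rangle)\,m$. This measure does not depend on $k$. Let $R$ be the function that Lemma 3.2 associates with it.

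Fix $z$, and number an orthonormal eigenbasis of $A(z)$ by decreasing eigenvalue. Let $\Pi_j$ project onto the vectors numbered $2^j-1,\dots,2^{j+1}-2$. Put
$$\gamma_j=2^j\mu_{2^j-1}(A),\qquad r_j=2^{-j/\ell}\sigma_{2^j}(R).$$
Then $\|\gamma\|_1\le2\operatorname{tr}A$. By Hardy's inequality, $\|r\|_{\ell'}\le C\|R\|_{\ell'}$, with the Schatten norm on the right.

We estimate $\operatorname{tr}\Pi_j\beta_k$ in two ways, by Lemma 3.2 and by part (a) on $T_z$. This gives
$$|\operatorname{tr}\Pi_j\beta_k|\le C\min\big(2^{k+j/\ell}r_j,\;2^{-(k\ell+j)/2}\gamma_je_k^{1/2}\big).$$
Sum by Lemma 3.3, integrate in $z$, and use (2.3) and Hölder's inequality. We obtain
$$\Big|\sum_j\langle K_b\,du_j,du_j\rangle\Big|\le C\int\|R\|_{\ell'}^{\ell/d}(\operatorname{tr}A)^{2/d}\Big(\sum_ke_k\Big)^{1/d}dz\le Cn^{1-1/d}E^{1/d}.$$
By density this holds for all orthonormal families in $H$. Apply it separately to the eigenvectors of $iK_b$ with positive and with negative eigenvalues. ∎

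## 5. The flat model

On forms on $\mathbb R^d$, let $P_0$ be the projection onto the exact forms, and put $\mathcal R=(1-\Delta)^{-1}d^*$. Then
$$d\mathcal R=P_0-(1-\Delta)^{-1}P_0.\tag{5.1}$$
Let $Z\subset\mathbb R^d$ be compact and nonempty.

**Lemma 5.1.** *Let $e$ be a matrix of constant 1-forms. Define $K_0$ entrywise on 1-forms by $K_0\varphi=P_0\big(1_Z(\mathcal R\varphi)\,e\big)$. Then $K_0=1_ZK_0=K_01_Z$ modulo $\mathcal L^0$, and*
$$\mathcal W(K_0)=\frac{|Z|}{d(2\pi)^d}\int_{\mathbb S^{d-1}}\operatorname{tr}|e\cdot\xi|^d\,d\xi .$$

*Proof.* The operator $U=d(-\Delta)^{-1/2}$ is an isometry, and $P_0=UU^*$. The symbol of $(1-\Delta)^{-1}\sqrt{-\Delta}-(1-\Delta)^{-1/2}$ lies in $L_d$. The Kato–Seiler–Simon inequality therefore gives
$$K_0=U\,s(D)\,1_Z(1-\Delta)^{-1/2}U^*\pmod{\mathcal L^0},\qquad s(\xi)=-i\,e\cdot\xi .$$
The first assertion now follows from (2.1).

Choose a measurable singular value decomposition of $s$. By (2.1), its unitary factors can be moved outside, modulo $\mathcal L^0$. Its diagonal entries are continuous, and (2.2) applies to each of them. ∎

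We also need a Whitney-type smoothing off $Z$. For $w$ in the unit ball, put
$$\Phi_w(y)=y+\tfrac12\operatorname{dist}(y,Z)\,w.$$
Write $\mathbb E$ for the average over $w$, and set $\mathcal A\phi=\mathbb E\,\phi\circ\Phi_w$.

**Lemma 5.2.** *Let $\nu$ be a compactly supported measure with $\nu(B(z,r))\le c|B(z,r)|$ for all $z\in Z$ and $r>0$. There is a compactly supported $V$, with $0\le V\le C_dc$, such that $\int\mathcal A\phi\,d\nu=\int\phi V$ for all Borel $\phi\ge0$.*

*Proof.* On $Z$ we have $\mathcal A\phi=\phi$, and $\nu|_Z\le c\,dy$ by differentiation of measures. For $y'\notin Z$, Fubini's theorem gives
$$V(y')=C_d\int_{|y-y'|<\operatorname{dist}(y,Z)/2}\operatorname{dist}(y,Z)^{-d}\,d\nu(y).$$
Let $z\in Z$ be nearest to $y'$, and put $r=|y'-z|$. On the domain of integration, $\operatorname{dist}(y,Z)\ge2r/3$ and $y\in B(z,2r)$. This proves the bound. ∎

## 6. Proof of Theorem 1.5

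In this section, $h$ denotes the sum of the functions $|df|$ over all the Jacobians occurring in $b$. Thus $h\in L_2\cap L_d$, the function $h$ is locally bounded, and $|b|\le Ch$. Let $\delta>0$ be small. Constants $C$ may depend on $b$, but not on $\delta$.

*Step 1. Almost flat pieces.* There are finitely many disjoint compact sets $\Sigma_i\subset S$, linear maps $\pi_i:\mathbb R^N\to\mathbb R^d$, numbers $\theta_i>0$ and matrices $e_i$ of constant 1-forms with the following properties.

- The integral of $h^2+h^d$ over $S\setminus\bigcup\Sigma_i$, with respect to $\mathrm{vol}$, is at most $\delta$.
- The map $\pi_i$ is injective on $\Sigma_i$. On the tangent spaces there, it preserves orientation and changes lengths by a factor in $[1-\delta,1+\delta]$.
- On $\Sigma_i$ one has $|\theta/\theta_i-1|\le\delta$ and $|{*b}-\pi_i^*e_i|\le\delta h$.

Indeed, $S$ is covered, up to a null set, by countably many $C^1$ submanifolds. By Lusin's theorem, $\{h>0\}$ is exhausted in measure by compact subsets of these on which all the data are continuous. Near each point of such a subset, the last two properties hold for a map $\pi$ that is an oriented isometry on the tangent space at that point. Take a finite cover, make it disjoint, and use inner regularity.

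Choose disjoint neighbourhoods $O_i\Subset\Omega$ of the $\Sigma_i$. Let $L_i(x)$ be the norm of $\pi_i$ on $(T_xS,g)$. The functions $h$ and $L_i$ are bounded on $O_i$ by a number $M$, which we keep fixed while shrinking the $O_i$. Put
$$\nu_i=\theta_i^{-1}(\pi_i)_\#\big((1+L_i)^{2d}\,m|_{O_i\setminus\Sigma_i}\big),$$
$$Z_i=\{z\in\pi_i\Sigma_i:\ \nu_i(B(z,r))\le\delta^2|B(z,r)|\text{ for all }r>0\}.$$
Here the balls are open, so $Z_i$ is compact. Let $G_i=\Sigma_i\cap\pi_i^{-1}Z_i$ and $G=\bigcup G_i$.

The maximal inequality gives $|\pi_i\Sigma_i\setminus Z_i|\le C\delta^{-2}\nu_i(\mathbb R^d)$, and this tends to zero as $O_i$ shrinks to $\Sigma_i$. We can therefore arrange that
$$\int_{S\setminus G}(h^2+h^d)\,d\mathrm{vol}\le2\delta,\qquad M^d\sum_i\theta_i^{-1}m(O_i\setminus G_i)\le\delta.\tag{6.1}$$
Discard the indices for which $Z_i$ is empty. Choose $\eta_i\in C_c^\infty(O_i)$ with $0\le\eta_i\le1$ and $\eta_i=1$ on $\Sigma_i$.

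*Step 2. Transplantation.* Take one copy of $\mathbb R^d$ for each $i$, and let $Z$ be the disjoint union of the $Z_i$. Let $\Psi_{i,w}=\Phi_w\circ\pi_i$, where $\Phi_w$ is formed with $Z_i$. For a $k$-form $\varphi=(\varphi_i)$, define
$$B_k\varphi=\sum_i\theta_i^{-1/2}\eta_i\,\mathbb E\,\Psi_{i,w}^*\varphi_i .$$
On $O_i$ we have
$$|B_k\varphi|^2\le C\theta_i^{-1}(1+L_i)^{2d}(\mathcal A|\varphi_i|^2)\circ\pi_i.$$
The image of $\theta_i^{-1}(1+L_i)^{2d}m|_{O_i}$ under $\pi_i$ is at most $C\,dy+\nu_i$. Hence $\|B_k\|\le C$ by Lemma 5.2. Moreover, $B_k\varphi$ depends only on the restriction of $\varphi$ to a bounded set.

On 1-forms, put
$$B=B_1,\qquad\tilde B=*B_{d-1}*^{-1},\qquad J=1_GB .$$
Almost everywhere on $S\cap\pi_i^{-1}Z_i$ we have $\Psi_{i,w}^*=\pi_i^*$, because the distance function attains its minimum there. Elsewhere $\Psi_{i,w}$ avoids $Z_i$. Using $\nu_i|_{Z_i}\le\delta^2dy$ and Step 1, we find that, in operator norm,
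$$\begin{gathered}J=J1_Z,\qquad B1_Z=J+O(\delta),\qquad\tilde B1_Z=J+O(\delta),\\ J^*J=1_Z+O(\delta),\qquad JJ^*=1_G+O(\delta).\end{gathered}\tag{6.2}$$

Write $\equiv$ for equality modulo compact operators. We claim that
$$BP_0\equiv dB_0\mathcal R,\qquad(1-P)BP_0\equiv0,\qquad P\tilde B(1-P_0)\equiv0.\tag{6.3}$$
By (5.1) and Rellich's theorem, $B_kP_0\equiv B_kd\mathcal R$.

For a Schwartz 1-form $\varphi$, the function $B_0\mathcal R\varphi$ is Lipschitz with compact support, so its differential lies in $H$. This differential differs from $Bd\mathcal R\varphi$ by the terms containing $d\eta_i$. By Lemma 5.2, these terms are bounded by a local $L_2$ norm of $\mathcal R\varphi$, and so they define a compact operator. This proves the first two relations.

For a Schwartz $(d-1)$-form $\varphi$ and $v\in C_c^\infty(\Omega)$, formula (2.3) gives
$$\langle *B_{d-1}d\mathcal R\varphi,dv\rangle=-\sum_i\theta_i^{-1/2}\int_Td\eta_i\wedge\mathbb E\,\Psi_{i,w}^*\mathcal R\varphi_i\wedge d\bar v .$$
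As before, it follows that $P{*}B_{d-1}P_0$ is compact. Since $1-P_0=*P_0*^{-1}$ on 1-forms, this is the third relation.

*Step 3. Comparison with the model.* Fix one entry of $b$, and write $K=PK_bP$ for the corresponding operator. Write $Y\approx Y'$ if $\|Y-Y'\|_*\to0$ as $\delta\to0$.

Let $W=P(1-B\tilde B^*)P$. Then $\|W\|\le C$, and $W\equiv(1-B\tilde B^*)P$ by (6.3). By (6.2),
$$1_GB\tilde B^*=J(\tilde B1_Z)^*=1_G+O(\delta).$$
Hence $\|1_GW\|_{\rm ess}\le C\delta$. Corollary 4.2 and (6.1) give $KW\approx0$. Using (6.3) again, we obtain
$$K\approx KB\tilde B^*P\approx K(dB_0\mathcal R)\tilde B^*P.\tag{6.4}$$

By definition, $K\,du=P(u\,{*b})$. This extends to compactly supported Lipschitz $u$ by mollification. Thus $K\,dB_0\mathcal R=PX$, where $X\varphi=(B_0\mathcal R\varphi)\,{*b}$. The flat counterparts of these operators are
$$X_0\varphi=\big(1_{Z_i}(\mathcal R\varphi_i)\,e_i\big)_i,\qquad K_0=P_0X_0.$$
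By (2.2), $\|X_0\|_*\le C$.

Estimate $X-JX_0$ separately on $G_i$ and on $O_i\setminus G_i$. This gives
$$\|(X-JX_0)\varphi\|^2\le\sum_i\int V_i|\mathcal R\varphi_i|^2,\qquad V_i=C\delta^2\,1_{Z_i}\,h^2\circ(\pi_i|_{\Sigma_i})^{-1}+CM^2V_i'.$$
Here $V_i'$ comes from Lemma 5.2, applied to the image of $\theta_i^{-1}m|_{O_i\setminus G_i}$. Thus $V_i'\le C$ and $\int V_i'=\theta_i^{-1}m(O_i\setminus G_i)$. By (6.1), $\sum_i\int V_i^{d/2}\le C\delta$. Hence (2.2) and (6.2) give $X\approx JX_0\approx\tilde BX_0$. Together with (6.3) and (6.4), this yields
$$K\approx P\tilde BK_0\tilde B^*P.$$

For $Y=K_0$ and $Y=K_0^*$, Lemma 5.1 gives $Y=P_0Y\approx1_ZY$. By (6.2) and (6.3),
$$P\tilde BY\approx PJY\approx PBY\approx BY\approx JY .$$
Applying this on the left and then on the right, we conclude that $K\approx JK_0J^*$.

*Step 4. Conclusion.* The operator $J$ is the same for all entries, so the last relation holds for the whole matrix. By (6.2), $J$ is within $O(\delta)$ of a partial isometry $J_1$ with initial projection $1_Z$. Thus $K_b\approx J_1K_0J_1^*$, and Lemma 5.1 gives
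$$\mathcal W(J_1K_0J_1^*)=\frac1{d(2\pi)^d}\sum_i|Z_i|\int_{\mathbb S^{d-1}}\operatorname{tr}|e_i\cdot\xi|^d\,d\xi .$$
By Step 1 and (6.1), this differs by $O(\delta)$ from the integral in Theorem 1.5. The limit lemma completes the proof. ∎

## 7. Proof of Theorems 1.1 and 1.2

*Proof of Theorem 1.2.* Use the induced metric on $S$, and suppose first that $f$ is Lipschitz with $\|df\|_2<\infty$. By (2.3), $\mathbf df=\pm K_b$, where $b$ has the entries $df\wedge dx_I\wedge dx_J$ with $|I|=p-1$ and $|J|=d-p-1$.

Restriction of covectors to $T_xS$ is a coisometry. Hence the only nonzero singular value of $*(b\wedge\xi)$ is $|df\wedge\xi|$, with multiplicity $\binom{d-2}{p-1}$. Theorem 1.5 gives the asymptotics for such $f$.

In general, let $f^{(k)}$ be a $2^{k+1}$-Lipschitz extension to $\mathbb R^N$ of $f|_{\{h\le2^k\}}$, with $f^{(k)}=0$ if that set is empty. The approximate differential $df$ equals $df^{(k)}$ a.e. on $\{h\le2^k\}$. Put $f_k=f^{(k+1)}-f^{(k)}$. Then
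$$|df_k|\le6\cdot2^k\,1_{\{h>2^k\}},\qquad\sum_k|df_k|\le12h,\qquad\sum_k2^{k(d-2)}\|df_k\|_2^2\le C\|h\|_d^d .$$
In particular, $\sum df_k=df$ in $L_d$. Use Theorem 1.4(a) if $d=2$ and Theorem 1.4(b) if $d\ge3$. It follows that $\sum\mathbf df_k$ converges in $\mathcal L_{d,\infty}$, with norm at most $C_N\|h\|_d$.

It remains to identify the sum. As $k\to-\infty$, the form of $\mathbf df^{(k)}$ tends to zero on test forms, by (2.3). As $k\to+\infty$, it tends to the form of $\mathbf df$ by dominated convergence, since $|f^{(k)}|\le C(1+h)$ on compact sets. Hence the sum is $\mathbf df$, and the limit lemma gives the asymptotics. ∎

*Proof of Theorem 1.1.* Sufficiency and the upper bound follow from Theorem 1.4(a). Conversely, suppose that $A=\max_j\|\mathbf dx_j\|_{d,\infty}$ is finite. For $|J|=d-1$, the form $q(u,v)=\int_Tu\,dx_J\wedge d\bar v$ is, up to sign, an entry of some $\mathbf dx_j$. Fix $J$ and $l$, and put $\tau=\langle\vec T,dx_J\wedge dx_l\rangle$.

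*Step 1. Counting cubes.* Let $Q$ run through a grid of cubes of side $r$. Choose real $\eta_Q\in C_c^\infty(2Q)$ such that $\sum\eta_Q^2=1$, $|\nabla\eta_Q|\le C/r$, and $\eta_Q\ge c$ on $\frac32Q$. For $u_Q=\eta_Qe^{ix_l/r}$ we have
$$|q(u_Q,u_Q)|=\frac1r\Big|\int\eta_Q^2\tau\,d\|T\|\Big|,\qquad\mathcal E(u_Q)\le Cr^{-2}\|T\|(2Q).$$

Call $Q$ *$\varepsilon$-good* if $|\int\eta_Q^2\tau\,d\|T\||>\varepsilon\|T\|(2Q)$. For such cubes, $|q(u_Q,u_Q)|\ge c\varepsilon r\,\mathcal E(u_Q)>0$. The cubes split into $3^N$ families with disjoint doubles, and on each family both forms are diagonal. Hence
$$\#\{\varepsilon\text{-good cubes}\}\le C_NA^d(\varepsilon r)^{-d}.\tag{7.1}$$

*Step 2. Rectifiability.* As $r\to0$,
$$\sum_Q\Big|\int\eta_Q^2\tau\,d\|T\|\Big|\to\int|\tau|\,d\|T\|.$$
This is clear for continuous $\tau$ and follows in general by density in $L_1$. Therefore the sum of $\int\eta_Q^2|\tau|\,d\|T\|$ over the cubes that are not good is at most $C\varepsilon\mathbf M(T)+o(1)$. By (7.1), the good cubes with $\|T\|(2Q)<\varepsilon^{d+1}r^d$ contribute at most $C\varepsilon A^d$.

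Thus $\|T\|(B(x,2\sqrt N\,r))\ge\varepsilon^{d+1}r^d$ outside a set of $|\tau|\|T\|$-measure $O(\varepsilon)+o(1)$. Apply Fatou's lemma and let $\varepsilon\to0$. The set where $\|T\|$ has upper $d$-density zero is then null for $|\tau|\|T\|$. Since $J$ and $l$ are arbitrary, it is null for $\|T\|$.

A normal current whose mass measure has positive upper $d$-density almost everywhere is rectifiable [Si, Theorem 32.1]. Hence $T$ is rectifiable.

*Step 3. The measure of $S$.* Almost every $x\in S$ is a Lebesgue point of $\vec T$ at which $\|T\|$ has a finite positive $d$-density. For all small $r$, the cube containing such a point is $\varepsilon_N$-good for some pair $(J,l)$, where $\varepsilon_N>0$ depends only on $N$.

Consider the set of points for which this holds for all $r<r_0$. By (7.1), for each such $r$ it is covered by $C_NA^dr^{-d}$ cubes of side $r$. Its Hausdorff measure is therefore at most $C_NA^d$. Letting $r_0\to0$ gives $\mathcal H^d(S)\le C_NA^d$. ∎

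*Proof of Corollary 1.3.* For smooth $f$ with $df\in L_2$, the assertions follow from Theorems 1.4(a) and 1.5. They extend to all $f$ with $df\in L_2$ by Meyers–Serrin approximation.

Conversely, let $\mathbf df\in\mathcal L_{2,\infty}$, and mollify $f$ in a coordinate disc. On a smaller disc $D$, the operator of the mollified function $f_\varepsilon$ is an average of compressions of $\mathbf df$. The lower bound already proved, applied on $D$, gives $\|df_\varepsilon\|_{L_2(D)}\le C\|\mathbf df\|_{2,\infty}$. Hence $df\in L_{2,\rm loc}$. Now apply the same lower bound to $f$ on an exhaustion by relatively compact open sets. ∎

*Proof of Corollary 1.6.* By Stokes' formula, the Hessian in the direction $X$ is at least
$$\int|d\Phi|^{d-2}|dX|^2+2c\sum_{i<j}\pm\int X_i\,b_{ij}\wedge dX_j,$$
where $b_{ij}$ is the wedge product of the $d\Phi_l$ with $l\ne i,j$. Suppose that this form is negative definite on an $n$-dimensional space of smooth maps. For small $\varepsilon$, it remains so when the first term is replaced by the Dirichlet integral of the metric $g_\varepsilon=(|d\Phi|^2+\varepsilon)g$.

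In this metric $|d\Phi_l|\le1$. Theorem 1.4(a) and the variational principle give $n\le C_d|c|^d\,\mathrm{vol}(M,g_\varepsilon)$. Let $\varepsilon\to0$. ∎

**Remark 7.1.** For $d\ge3$, the bounds fail if $\mathbf df$ is replaced by the full corner $(1-P)fP$ of the intrinsic projection. On $\mathbb S^2\times\varepsilon\mathbb T^{d-2}$, let $f,u,v$ be the coordinates of the sphere. Testing with $du$ and the coclosed form $*_{\mathbb S^2}dv$ gives $\|(1-P)fP\|\ge\frac12$, while the volume tends to zero.

**Remark 7.2.** For $d\ge3$, the right side in Theorem 1.4(a) cannot be replaced by $C_d\|df\|_d^d$. Take $T=\partial(B^3\times B^{d-2})$, with coordinates $(f,u,v,y)$, and put $x=\varepsilon y$. Use the metric
$$g_{\mathbb S^2}+\varepsilon^2dy^2\ \text{ on }\ \mathbb S^2\times B^{d-2},\qquad\varepsilon^2(df^2+dy^2)+\varepsilon^4(du^2+dv^2)\ \text{ on }\ B^3\times\mathbb S^{d-3}.$$
Then $\|du\|_2^2$, $\|dv\|_2^2$ and $|\langle K_b\,du,dv\rangle|$ are all comparable to $\varepsilon^{d-2}$. So $\|K_b\|\ge c>0$, whereas $\|df\|_d^d=O(\varepsilon^{d-2}+\varepsilon^2)$.
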